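\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,esint,mathrsfs}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{cl}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{clm}{Claim}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\e}{\varepsilon}
\newcommand{\LL}{\mathsf{L}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[]{Expanding Ricci solitons coming out of four-dimensional cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every cone over a closed orientable $3$-manifold of positive scalar curvature is the asymptotic cone of a gradient expanding Ricci soliton on an orbifold with isolated singularities. If the cone has nonnegative scalar curvature, the soliton can be chosen with nonnegative scalar curvature. This confirms a conjecture of Bamler and Chen. The proof bounds the volume ratio by means of a warped function which is defined without any symmetry.
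\end{abstract}

\maketitle

\section{Introduction}

A \textit{Ricci flow} is a family of metrics with $\partial_tg=-2\Ric(g)$. The simplest flows that come out of a singular space are generated by \textit{gradient expanding solitons}, that is, by complete spaces $(\M,g)$ with a function $u$ such that
\begin{equation}\label{soliton}
\Ric(g)+\tfrac12g=\nabla^2u .
\end{equation}
Suppose that the complement of a compact set in $\M$ is identified with $(1,\infty)\times\Sigma$. For a metric $\gamma$ on the closed manifold $\Sigma$, put $g_\gamma=dr^2+r^2\gamma$ and $X_0=\frac r2\partial_r$. We call a solution of \eqref{soliton} an \textit{expander with link $\gamma$} if
\begin{equation}\label{AC}
\nabla u=X_0\ \text{ for large }r,\qquad g-g_\gamma=O_\infty(r^{-2}).
\end{equation}
Here $O_\infty(r^{-k})$ means that the $j$-th derivative is $O(r^{-k-j})$ for every $j$. An expander generates a Ricci flow coming out of the cone $g_\gamma$ with $|{\Rm}|\le\Lambda/t$.
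\medskip

Four-dimensional Ricci flows can form conical singularities, and expanders are the natural candidates for continuing the flow \cite{GS}. Every cone admits a formal expander \cite{LW}. Complete ones exist when the cone has positive curvature operator \cite{SS,De}, for suitable K\"ahler cones \cite{CD}, and in symmetric situations such as those of \cite{NW} on $\R^3\times S^1$. R. Bamler and E. Chen \cite{BC} developed a degree theory in dimension four, which produces an expander for every cone of nonnegative scalar curvature over a \textbf{spherical space form}; see also \cite{BCC}. By Perelman's work, a general closed connected orientable $3$-manifold of positive scalar curvature is the boundary of an orbifold
\begin{equation}\label{N}
\mathcal N=(D^4/\Gamma_1)\,\natural\cdots\natural\,(D^4/\Gamma_m)\,\natural\,(S^1\times D^3)\,\natural\cdots\natural\,(S^1\times D^3),
\end{equation}
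where $\natural$ is the boundary connected sum. Bamler and Chen conjectured that every orientable four-dimensional cone of nonnegative scalar curvature is asymptotic to an expander of nonnegative scalar curvature on the interior of such an $\mathcal N$ \cite[Question 1.1 and Section 1.4]{BC}.
\medskip

We prove this conjecture. The cone has nonnegative scalar curvature exactly when $\scal(\gamma)\ge6$, but for existence we only need \textbf{positive scalar curvature on the link}.

\begin{thm}\label{main}
Let $(\Sigma,\gamma)$ be a closed, connected and orientable $3$-manifold with $\scal(\gamma)>0$, and let $\mathcal N$ be as in \eqref{N} with $\partial\mathcal N\cong\Sigma$. Then, for a suitable identification of $\partial\mathcal N$ with $\Sigma$, the interior $\M$ of $\mathcal N$ carries an expander with link $\gamma$.
\end{thm}

\begin{cl}\label{conj}
If $\scal(g_\gamma)\ge0$, then the expander can be chosen with $\scal(g)\ge0$.
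\end{cl}

Theorem \ref{main} goes beyond \cite{BC} already for $\Sigma=S^3$. The larger class of links is also what gives access to connected sums. A degree argument needs one link over which \textit{all} expanders are understood, and for a space form this is the round metric. In general, $\M$ has a convex cocompact hyperbolic metric whose conformal infinity contains a metric $\gamma_*$ with $\scal(\gamma_*)=6$. We use a large multiple of it.

\begin{thm}\label{pinch}
For every $\e>0$ and all sufficiently large $\lambda$, there is an expander on $\M$ with link $\lambda^2\gamma_*$, and \textbf{every} such expander satisfies
\begin{equation}\label{pinching}
-\tfrac16-\e\le\sec\le\e .
\end{equation}
\end{thm}

The pinching implies strict stability, so all these expanders count positively in the degree.
\medskip

Our a priori estimates resemble those of M. Hsiao \cite{Hs} for rotationally symmetric flows: the maximum principle bounds the warped function from below, this bounds the volume ratio, and a blow-up argument then bounds the curvature. In the absence of symmetry, we compare $u$ with the potential of a cusp soliton, the four-dimensional version of an example of D. Ramos \cite{Ra}, and pull back its warped function. The resulting estimate (Proposition \ref{warp}) is modelled on J. M. Lee's gradient estimate for Poincar\'e--Einstein metrics \cite{Lee}. For large links we sharpen the volume ratio bound by adapting the comparison between Yamabe constant and relative volume due to G. Li, J. Qing and Y. Shi \cite{LQS}. The main work is to carry that comparison across the region where the soliton is neither almost Einstein nor almost conical (Lemma \ref{contact}). The error has order $\lambda^{-\beta}$, where $\beta=(\sqrt{33}-3)/2>4/3$, while a deviation from the cusp soliton in this region would produce a larger gain.
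\medskip

Section \ref{s2} introduces the warped function and bounds it from below. Section \ref{s3} contains the estimates for volume ratio and curvature, and Section \ref{s4} the perturbation theory. Theorems \ref{main} and \ref{pinch} are proved in Section \ref{s5}, and Corollary \ref{conj} in Section \ref{s6}.

\section{An elementary property of conical expanders}\label{s2}

Fix $\mathcal N$. By Klein's combination theorem, $\mathcal N=(\mathbb H^4\cup\Omega)/\Gamma$, where $\Gamma\cong\Gamma_1*\cdots*\Gamma_m*\mathbb Z*\cdots*\mathbb Z$ is convex cocompact with domain of discontinuity $\Omega\subset S^3$. If the balls used in the combination are small, then $w=\sum_{\phi\in\Gamma}|\phi'|^{1/2}$ converges on $\Omega$, and $w^4g_{\text{std}}$ is an invariant metric of positive scalar curvature (cf. \cite{SY}). The solution of the Yamabe problem gives a conformal metric $\gamma_*$ on $\Sigma$ with $\scal(\gamma_*)=6$. The universal orbifold cover $\tM$ is diffeomorphic to $\R^4$. Local arguments take place on $\tM$, and \textit{bounded geometry} means bounds there for $\inj^{-1}$ and all $|\nabla^j{\Rm}|$.

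Write $\Delta_u=\Delta+\nabla_{\nabla u}$. After adding a constant to $u$, an expander satisfies the standard identities
\begin{equation}\label{ids}
\Delta u=\scal+2,\qquad\Delta_uu=u,\qquad\Delta_u\scal=-\scal-2|{\Ric}|^2 .
\end{equation}
The maximum principle gives $\scal\ge-2$. Hence $\Delta u\ge0$ and $|\nabla u|^2\le u$, and $u>0$ by the strong maximum principle.

Consider $d\rho^2+a(\rho)^2|dy|^2$ on $\R\times\R^3$ with potential $U(\rho)$. For $H=a'/a$ and $F=U'$, equation \eqref{soliton} and the normalization in \eqref{ids} become
\begin{equation}\label{ode}
H'=\tfrac12-3H^2-HF,\quad F'=HF-2H',\quad U+1=6H^2+6HF+F^2.
\end{equation}
Put $H_0=1/\sqrt6$, and note that $\beta^2+3\beta=6$.

\begin{lm}[Cusp soliton]\label{cusp}
There is a solution of \eqref{ode} on $\R$ with $0<H<H_0$, $H'<0$, $F>0$, $F'>0$ and $-\frac16<\sec<0$. As $\rho\to-\infty$,
\[
a\sim\mathrm{const}\cdot e^{H_0\rho},\qquad U\asymp F\asymp H_0-H\asymp a^\beta,\qquad F'/F\to\beta H_0 .
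\]
As $\rho\to+\infty$, we have $a=\rho+O_\infty(\rho^{-1})$ and $F=\rho/2+O_\infty(\rho^{-3})$.
\end{lm}

\begin{proof}[Proof of Lemma \ref{cusp}]
The point $(H,F)=(H_0,0)$ is a saddle with unstable eigenvalue $\beta H_0$ and eigenvector $(-1,\beta+6)$. Take the unstable branch with $F>0$. This gives the behavior at $-\infty$. The sectional curvatures are $-H^2$ and $K=2H^2+HF-\frac12$, and
\[
F'=\tfrac12+3K,\quad K'=-(F+2H)K-2H^3,\quad H''=-(6H+F)H'-HF'.
\]
These equations and \eqref{ode} preserve $H>0$, $H'<0$ and $-\frac16<K<0$, so the solution is global. If $F$ were bounded, then $K\to-\frac16$ and $K'\ge F/6+o(1)$, which is absurd. So $F\to\infty$. As $HF<\frac12$, we get $H\to0$, $K\to0$ and $F\sim\rho/2$. Differentiating the equation for $K$ gives $K^{(j)}=O(\rho^{-4-j})$ by induction. It remains to translate $\rho$ and to rescale $a$.
\end{proof}

We will use the following functions of $\rho$:
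\begin{gather*}
\ell=HF-H',\quad G=\tfrac12(F+H-H_0),\quad k=F+F'/F,\quad b=k+H-F/2,\\
c_1=2Hk+k'-3H'-2F'+\tfrac12,\qquad c_2=F'-k'-H^2 .
\end{gather*}
Then $\ell\asymp\min\{F,1\}\asymp H_0-H$, $G'=\ell/2$ and $0<G\le\min\{F/2,C\ell/H\}$. The functions $c_1,c_2$ are bounded. Let $\omega>0$ be the solution of
\[
\omega'+\Big(3H+2k-F-\frac{HF}{2H+F}\Big)\omega=\frac6{a^2(2H+F)}
\]
obtained by integrating from $-\infty$, and put $\zeta=(6+a^2HF\omega)/(4H+2F)$. Differentiation with \eqref{ode} gives
\begin{equation}\label{omega}
\tfrac12\omega''+(\tfrac32H+b)\omega'+c_1\omega=0,\qquad\zeta'=-\tfrac12a^2\ell\omega .
\end{equation}
At $-\infty$ we have $\omega\asymp a^{-2}$, $\omega^{(j)}/\omega\to(-2H_0)^j$ and $\zeta=\frac3{2H_0}+O(a^\beta)$. At $+\infty$ we have $\omega=24\rho^{-4}+O_\infty(\rho^{-6})$ and $\zeta=O(\rho^{-1})$.
\medskip

Now let $(g,u)$ be any expander on $\M$. Define a function $\rho$ on $\M$ by $u=U(\rho)$, so that $a,H,F,\dots$ become functions on $\M$. We call $a$ the \textit{warped function}. The deviation from the cusp soliton is measured by
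\[
q=1-|\nabla\rho|^2,\qquad B=\nabla^2\rho-H(g-d\rho^2).
\]
If $\scal_0$ denotes the scalar curvature of the cusp soliton, then \eqref{ids} gives
\begin{equation}\label{rho}
\Delta\rho=3H+kq,\qquad\scal=\scal_0(\rho)+F^2q .
\end{equation}
Inserting $\Ric=F\nabla^2\rho+F'd\rho^2-\frac12g$ into the Bochner formula for $\rho$, we get
\begin{equation}\label{q}
-\tfrac12\Delta q-b\langle\nabla\rho,\nabla q\rangle=|B|^2+c_1q+c_2q^2 .
\end{equation}

\begin{lm}[Uniform asymptotics]\label{asym}
The constants in this lemma depend only on bounds for the geometry of $\gamma$. After a compactly supported diffeomorphism, $\nabla u=X_0$ on $\{r\ge r_0\}$, and there $g$ has an asymptotic expansion $g_\gamma-2\Ric(g_\gamma)+\cdots$ in powers of $r^{-2}$, with uniform remainders. Its coefficients are universal polynomials in the curvature of $\gamma$ and its derivatives. For some $\rho_0>0$, the set $\{\rho\ge\rho_0\}$ lies in $\{r\ge r_0\}$, and on it
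\[
\rho=r+O_\infty(r^{-1}),\quad\nabla^2u>0,\quad|B|\le C\rho^{-3},\quad q/\omega=\tfrac16\scal(\gamma)+O(\rho^{-2}).
\]
\end{lm}

\begin{proof}[Proof of Lemma \ref{asym}]
Extend the coordinates on the end to $(0,\infty)\times\Sigma$ by the flow $\phi_\tau$ of $\nabla u$. In these coordinates the Ricci flow $g(t)=t\phi^*_{-\log t}g$ converges locally smoothly to $g_\gamma$ as $t\to0$. For $t\ge t_0>0$ its lift to $\tM$ is complete with bounded curvature. For such flows, pseudolocality \cite{Pe,Lu} turns curvature and volume bounds on an initial ball into a curvature bound at its center for a definite time. Apply this and Shi's estimates from time $t_0$, and let $t_0\to0$. We find that $g(t)$ is smooth with uniform bounds on $\{\frac12\le r\le2\}\times[0,t_1]$, for a uniform $t_1>0$.

Rescaling Taylor's formula at $t=0$ gives the expansion of $g$, and hence that of $u=\scal+2+|X_0|^2$. Since $u$ is subharmonic, it is uniformly bounded outside $\{r\ge r_0\}$. The last formula follows from \eqref{rho} and $\scal(g_\gamma)=(\scal(\gamma)-6)r^{-2}$.
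\end{proof}

\begin{prop}[Lower bound for the warped function]\label{warp}
There are universal constants $\kappa_0,C_0,c>0$ with the following property. If $\scal(\gamma)\ge6\kappa$ and $0<\kappa\le\kappa_0$, then every expander with link $\gamma$ satisfies
\begin{equation}\label{q0}
q\ge q_0:=(\kappa-C_0\kappa^2)\,\omega(\rho)>0 .
\end{equation}
In particular $|\nabla\rho|\le1$ and, because $q\le1$, we have $a\ge c\sqrt\kappa$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{warp}]
We first show that $q>0$. Eliminating $H$ from \eqref{ode} on the branch $2H+F>0$ gives
\[
\frac{d(F^2)}{dU}=2U+F^2-F\sqrt{3F^2+6U+6}.
\]
The solutions lying on or above that of Lemma \ref{cusp} exist for all $U>0$ and foliate the region above it. The set $\{q\le0\}$ is compact by Lemma \ref{asym}. If it is nonempty, there is a highest leaf $\bar F$ met by the image of $(u,|\nabla u|)$. Formula \eqref{q} uses only \eqref{ode}, so it holds, with the coefficients of this leaf, for $\bar q=1-|\nabla u|^2/\bar F(u)^2$. This function is nonnegative and vanishes somewhere. By the strong maximum principle it vanishes identically, which is false at a minimum of $u$.

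Next let $P=q/\omega$. By \eqref{omega}--\eqref{q},
\begin{equation}\label{P}
\Delta P+2b_1\langle\nabla\rho,\nabla P\rangle\le-c_3P^2,
\end{equation}
where $b_1=b+\omega'/\omega$ and $c_3=2c_2\omega-\omega''+(k-2b)\omega'$. At $-\infty$ we have $c_3/\omega\to2(\beta-1)H_0^2$, so $c_3>0$ on some interval $(-\infty,\rho_-]$. At $+\infty$ we have $c_3=O(\rho^{-6})$ and $b_1\sim\rho/4$.

Choose a smooth $\varphi\ge0$ which vanishes near $-\infty$, exceeds $2|c_3|$ on $[\rho_-,\infty)$, and is $O(\rho^{-4})$. Solve $\psi''+2b_1\psi'=-\varphi$ with $\psi'=0$ near $-\infty$ and $\psi(+\infty)=0$. Then $\psi'\le0$ and $0\le\psi\le C_0$ for some $C_0$.

For small $t>0$ we have $P>t-t^2\psi(\rho)$. Suppose this first fails at some $t<\kappa$. Since $\liminf P\ge\kappa$ at infinity, the two sides touch at a point. There \eqref{P} and \eqref{rho} give $t^2(1-q)\varphi\le-c_3P^2$. This is impossible for $\rho\le\rho_-$. For $\rho\ge\rho_-$ it is impossible because $P\le t$ and $q\le\kappa_0\omega\le\frac12$, if $\kappa_0$ is small. Letting $t\to\kappa$ proves \eqref{q0}.
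\end{proof}

\section{Volume ratio and curvature estimates}\label{s3}

\subsection{Curvature estimate}
Where $|\nabla u|$ is bounded, \eqref{soliton} gives Laplacian and relative volume comparison \cite{WW}. In particular, if $|\nabla u|\le A$ on $B(p,R)$, then $\Delta d_p\le3H_0\coth(H_0d_p)+2A$ on this ball.

\begin{lm}\label{curv}
Let $(g,u)$ be an expander on $\M$ and $p\in\tM$. If $u(p)\le u_0$ and $\vol B(p,1)\ge v>0$, then the geometry of $B(p,1)$ is bounded in terms of $u_0$ and $v$.
\end{lm}

\begin{proof}[Proof of Lemma \ref{curv}]
This argument is known; compare \cite{CG,BC}. Volume comparison bounds the volume ratios of all small balls near $p$. By Shi's estimates for the associated flow and the Cheeger--Gromov--Taylor theorem, it suffices to bound the curvature. If this fails, point picking and rescaling give a complete nonflat limit. It is Ricci flat, since the rescaled $|\nabla u|$ tends to zero, and it has Euclidean volume growth. By \cite{CN} it is asymptotically locally Euclidean, and its group $\Gamma'$ at infinity is nontrivial by Bishop's theorem.

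A large compact part of the limit, bounded by $S^3/\Gamma'$, embeds in $\tM\subset S^4$. By Mayer--Vietoris and duality, this part is a rational homology ball and $H_1(S^3/\Gamma')$ is a direct double. Hence $\Gamma'$ is binary dihedral or binary icosahedral (see \cite{CH}). The Hitchin--Thorpe inequality $2(\chi-|\Gamma'|^{-1})\ge3|\tau+\eta(S^3/\Gamma')|$ of \cite{Na} gives $3|\eta|<2$. On the other hand, it is an equality for Kronheimer's space with the same group, where $|\tau|=\chi-1\ge4$. This gives $3|\eta|>2$, a contradiction.
\end{proof}

\begin{prop}\label{compact}
For every $\rho_1$, the set $\{\rho\ge\rho_1\}$ has bounded geometry and lies within bounded distance of $\{\rho\ge\rho_0\}$. The bounds depend only on $\rho_1$ and on bounds for the geometry of $\gamma$. If $\gamma_j\to\gamma$ smoothly and $\scal(\gamma)>0$, then expanders on $\M$ with links $\gamma_j$ subconverge smoothly, after compactly supported diffeomorphisms, to an expander on $\M$ with link $\gamma$.
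\end{prop}

\begin{proof}[Proof of Proposition \ref{compact}]
Let $\rho_1\le\rho(p)\le\rho_0$, and maximize $u-\e\sqrt{1+d_p^2}$ over $\{\rho\le\rho_0\}$. At an interior maximum we would have $U(\rho_1)\le u=\Delta_uu\le C\e$. So for a definite small $\e$ the maximum is on $\{\rho=\rho_0\}$, at distance at most $C/\e$ from $p$. Lemma \ref{asym} and volume comparison now bound $\vol B(p,1)$ from below, and Lemma \ref{curv} applies.

In the last assertion, $\rho$ is uniformly bounded below by Proposition \ref{warp}. So the sets $\{\rho\le\rho_0\}\subset\M$ have bounded geometry and diameter. We conclude by Cheeger--Gromov compactness and Lemma \ref{asym}.
\end{proof}

\subsection{A priori estimates for volume ratio with large links}
In this subsection $(g,u)$ is an expander on $\M$ with link $\gamma=\lambda^2\gamma_*$, where $\lambda$ is large. We put $\kappa=\lambda^{-2}$ and $s=q-q_0\ge0$. \textbf{All constants are independent of $\lambda$ and of the expander.}

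\begin{lm}\label{excess}
If the geometry of $\{\rho\ge\rho_1-1\}$ is bounded by constants $\Lambda$, then
\begin{equation}\label{harnack}
|\nabla s|+|B|^2\le C(\Lambda)(1+\rho_+)^2(s+q_0^2)^{99/100}\quad\text{on }\{\rho\ge\rho_1\}.
\end{equation}
On $\{\rho\ge\rho_0\}$ we have, for every $N$,
\begin{equation}\label{outer}
|B|=O(\kappa\rho^{-3}+\rho^{-N}),\quad\nabla s=O(\kappa\rho^{-5})\nabla\rho+O(\kappa^{3/2}\rho^{-5}+\rho^{-N}).
\end{equation}
\end{lm}

\begin{proof}[Proof of Lemma \ref{excess}]
Since $0\le q_0\le q\le1$, equations \eqref{omega}--\eqref{q} give
\begin{equation}\label{s}
-\tfrac12\Delta s-b\langle\nabla\rho,\nabla s\rangle=|B|^2+O(s+q_0^2).
\end{equation}
Rescale a ball of radius $c(\Lambda)/(1+\rho_+)$ about a point $x$ to unit size, so that the drift is bounded. The weak Harnack inequality \cite[Theorem 8.18]{GT} bounds the $L^1$ norm of $s$ on a smaller ball by $C(s+q_0^2)(x)$. All derivatives of $s$ are bounded, by elliptic regularity for \eqref{rho} and by Lemma \ref{asym}. Interpolation bounds the $C^2$ norm of $s$ by $C(s+q_0^2)(x)^{99/100}$. Scaling back and using \eqref{s} gives \eqref{harnack}.

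By Lemma \ref{asym}, $B$ and $q$ have expansions in powers of $\rho^{-1}$, starting at orders $3$ and $4$. The coefficients are universal polynomials in the curvature of $\gamma$ and its derivatives. They have no constant terms, because $B$ and $q$ vanish on the cusp soliton. So they are $O(\lambda^{-2})$, and their derivatives along $\Sigma$ are $O(\lambda^{-3})$. This proves \eqref{outer}.
\end{proof}

Fix $p\in\tM$ with $\delta:=a(p)$ small. Recall that $\delta\ge c/\lambda$. For a unit vector $v$ at $p$, let $\mathcal A_v(t)$ be the volume density in polar coordinates, set to zero beyond the cut time, and put
\[
\Theta(v)=\mathcal A_v(1)\,(H_0/\sinh H_0)^3 .
\]
On $B(p,1)$ we have $|\nabla u|\le F\le C\delta^\beta$, so $\Theta\le1+C\delta^\beta$.

Let $T$ be very large compared with $\lambda$. Give $S_T=\{\rho=T\}\subset\tM$ the metric induced by $a(T)^{-2}g$. It is a copy of $\Omega$ with a $\Gamma$-invariant metric which equals $\gamma+O(T^{-2})$ in every $C^j$. Put $\LL=-8\Delta+6\kappa$ on $S_T$ and $Y=6|S^3|^{2/3}$. Since $(\Omega,\gamma)$ is conformal to a domain in $S^3$, the sharp Sobolev inequality gives
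\begin{equation}\label{sobolev}
\int_{S_T}\big(8|\nabla f|^2+6\kappa f^2\big)\ge(1-CT^{-2})\,Y\|f\|_{L^6}^2,\qquad f\in H^1(S_T).
\end{equation}
A geodesic from $p$ meets $S_T$ at most once, because $u$ is convex on $\{\rho\ge\rho_0\}$. Off the cut locus of $p$, the map $x\mapsto v(x)$ sending a point of $S_T$ to its direction at $p$ is therefore injective. Let $J$ be its Jacobian. For a large constant $C_1$, define
\[
\mathcal V(x)=\min\Big\{C_1\delta^2,\ 6(1+C_1\delta^\beta)\big(\Theta(v(x))J(x)\big)^{2/3}\Big\},
\]
and put $\mathcal V=C_1\delta^2$ on the cut locus. We choose $T$ so that the cut locus meets $S_T$ in a null set. Then $\mathcal V$ is upper semicontinuous and
\begin{equation}\label{normV}
\|\mathcal V\|_{L^{3/2}}\le(1+C_1\delta^\beta)\,Y\Big(\fint_{S^3}\Theta\Big)^{2/3}.
\end{equation}

\begin{lm}[Contact inequality]\label{contact}
Let $\rho_1\le0$, and let the geometry of $\{\rho\ge\rho_1-1\}$ be bounded by $\Lambda$. There is $\eta(\Lambda)>0$ with the following property. Let $\chi>0$ be a $C^2$ function on $S_T$ with $\LL\chi\ge-\chi$, and suppose that $d_p+\frac2{H_0}\log\chi$ attains its minimum over $S_T$ at $x$. Put $\xi^2=\kappa+100|\nabla\log\chi|^2(x)$. If $\xi\le\eta\,a(\rho_1)$, then
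\begin{equation}\label{contactineq}
\frac{\LL\chi}\chi(x)\le\mathcal V(x)+Ca(\rho_1)^\beta\xi^2+\frac CT .
\end{equation}
Suppose in addition that $s\ge s_0$ at all points with $\rho_0\le\rho\le\rho_0+1$ whose $\Omega$-coordinate is within distance $C$ of $x$. Then $\mathcal V(x)$ can be replaced by $C\delta^2-s_0/C$.
\end{lm}

\begin{rmk}
Only $\eta$ depends on $\Lambda$; the constants $C$ and $C_1$ do not. As in \cite{Hs}, this independence lets us bound the volume ratio before the curvature is under control everywhere.
\end{rmk}

\begin{proof}[Proof of Lemma \ref{contact}]
Put $f=-\frac2{H_0}\log\chi$, so that
\begin{equation}\label{fchi}
\LL\chi/\chi=4H_0\big(\Delta f-\tfrac12H_0|\nabla f|^2\big)+6\kappa .
\end{equation}

\textit{Step 1: the endpoint.} Up to a constant, $f$ touches $d_p|_{S_T}$ from below at $x$. Every minimizing geodesic from $p$ to $x$ thus has the same tangential velocity, and makes an angle $\theta<\pi/2$ with the outer normal $\nu$, where $\sin\theta=|\nabla f|/a(T)$. So there is only one such geodesic $c:[0,l]\to\tM$. Its endpoint is not conjugate, since otherwise $d_p|_{S_T}$ would have upper support functions with Hessians unbounded below. Hence $d_p$ is smooth at $x$.

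The trace of $\nabla^2d_p$ over $T_xS_T$ is at least $a^{-2}\Delta f+3H-CT^{-3}$, which is positive. Also $\nabla^2d_p\le C/T$, by Hessian comparison in the conical region. Since $\nabla^2d_p(\dot c,\cdot)=0$, we have $\nabla^2d_p(\nu,\nu)=\tan^2\theta\,\nabla^2d_p(w,w)$ for a unit vector $w\in T_xS_T$, and this is at least $-CT^{-3}$. Along $c$, define
\[
y=\Delta d_p-3H,\qquad V=\nabla\rho-\dot c,\qquad D=|V|^2,\qquad e=1-\dot\rho=\tfrac12(D+q).
\]
At $t=l$ we have found
\begin{equation}\label{end}
a^2y\ge\Delta f-C/T,\qquad a^2D=|\nabla f|^2+O(T^{-2}).
\end{equation}

\textit{Step 2: a Riccati inequality.} By \eqref{soliton}, $\frac d{dt}(\Delta d_p+\dot u)\le\frac12-\frac13(\Delta d_p)^2$. For $z=\Delta d_p+\dot u-3H-F=y-Fe$, this and \eqref{ode} give
\begin{equation}\label{z}
\dot z\le-2Hz-\tfrac13y^2-\ell e .
\end{equation}
Next, $\dot V=B\dot c-HV+He\nabla\rho$, $B\nabla\rho=-\frac12\nabla q-Hq\nabla\rho$ and $\langle\nabla\rho,V\rangle=\frac12(D-q)$. Therefore
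\begin{equation}\label{D}
\dot D+2HD=2H\langle\nabla\rho,V\rangle^2-\langle\nabla q,V\rangle-2B(V,V).
\end{equation}
Put $D_0=\xi^2/a^2$, $\hat D=\min\{D,D_0\}$ and $G_1=(G-G(\rho_1))_+$. Let $m(\rho)$ vanish for $\rho\le\rho_1$ and satisfy $m'=a^2\ell(\frac12q_0-D_0^{7/4})$ for $\rho>\rho_1$. For $\rho>\rho_1$ we have
\[
q_0\le CD_0\le C\eta^2,\qquad|m|+|m'|\le Ca^2\ell D_0 .
\]
We claim that $Z=z+G_1\hat D+m/a^2$ satisfies, almost everywhere,
\begin{equation}\label{Z}
\dot Z\le-2HZ-\tfrac13y^2-\tfrac14\ell s .
\end{equation}
Where $\rho\le\rho_1$, this follows from \eqref{z}. Where $\rho>\rho_1$, we use \eqref{z} and $G'=\ell/2$ to get
\begin{align*}
\dot Z+2HZ+\tfrac13y^2&\le-\tfrac12\ell(s+D-\hat D)-\ell D_0^{7/4}+\mathcal E,\\
\mathcal E&=G_1\big(\tfrac d{dt}\hat D+2H\hat D\big)+e(2Hm-m')/a^2 .
\end{align*}
It suffices to show that $\mathcal E\le\frac14\ell(s+D-\hat D)+\ell D_0^{7/4}$ when $\eta$ is small.

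The second term of $\mathcal E$ is at most $C\ell D_0e\le C\ell D_0(s+D-\hat D+D_0)$. Where $\hat D=D_0$, the first term equals $2G_1HeD_0$ and has the same bound. Where $D<D_0$ we use \eqref{D}. There $|\langle\nabla\rho,V\rangle|\le C\min\{D_0^{1/2},D_0+s\}$, and $|q_0'|\le CHD_0$. So the first term of $\mathcal E$ is at most
\[
C\ell\big(D_0^2+sD_0^{1/2}\big)+C\ell(1+\rho_+)\big(|\langle\nabla s,V\rangle|+|B|D_0\big).
\]
If $\rho\ge\xi^{-1/100}$, then \eqref{outer} with $N=305$ and $\kappa\le\xi^2$ bound the last product by $C\ell D_0(D_0+s)$. Otherwise $1+\rho_+\le CD_0^{-1/100}$, and \eqref{harnack} bounds it by
\[
C(\Lambda)\,\ell D_0^{-3/100}\Big((s+q_0^2)^{99/100}D_0^{1/2}+(s+q_0^2)^{99/200}D_0\Big).
\]
By Young's inequality, this is at most $\frac18\ell s+C(\Lambda)\ell D_0^{19/10}$. As $D_0\le\eta^2$, the claim follows.

\textit{Step 3: integration.} By \eqref{omega} and $\xi\le a(\rho_1)$,
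\[
m(T)\ge(\kappa-C_0\kappa^2)\big(\zeta(\rho_1)-\zeta(T)\big)-C\xi^{7/2}a(\rho_1)^{\beta-3/2}
\ge\frac{3\kappa}{2H_0}-Ca(\rho_1)^\beta\xi^2-\frac CT .
\]
At $t=l$ we have $\hat D=D$, so $Z=y+\big(\frac12(H-H_0)-G(\rho_1)\big)D-\frac12Fq+m/a^2$ there. With \eqref{fchi} and \eqref{end}, this gives
\begin{equation}\label{lower}
\LL\chi/\chi\,(x)\le4H_0\,a(T)^2Z(l)+Ca(\rho_1)^\beta\xi^2+C/T .
\end{equation}

It remains to bound $Z(l)$ from above. Laplacian comparison gives
\begin{equation}\label{start}
Z(1)\le3H_0(\coth H_0-1)+C\delta^\beta .
\end{equation}
The function $\alpha=a^2\exp(-2\int_t^lHe)\le a^2$ satisfies $\dot\alpha=2H\alpha$. So \eqref{Z} implies
\begin{equation}\label{crude}
a(T)^2Z(l)\le C\delta^2-\frac14\int_1^l\alpha\ell s\,dt .
\end{equation}
This is the first bound in the definition of $\mathcal V$.

For the second we may assume $Z(l)>0$. Then $Z>0$ on $[1,l]$ by \eqref{Z}. Put $Q=\mathcal A^{2/3}Z(Z+6H_0)$, where $\mathcal A=\mathcal A_{v(x)}$. Since $\dot{\mathcal A}=(3H+y)\mathcal A$, inequality \eqref{Z} gives
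\[
\mathcal A^{-2/3}\dot Q\le2(H_0-H)Z^2-\tfrac23(y-Z)Z^2-\tfrac23(y-Z)^2(Z+3H_0).
\]
Here $y-Z=Fe-G_1\hat D-m/a^2\ge-C\ell$, because $G_1\le F/2$ and $\hat D\le2e$. Hence $\dot Q\le C\ell ZQ$. Now $\rho(c(t))\le\rho(p)+t$ and $H$ is decreasing, so \eqref{Z} also gives $Z(t)\le C\delta^2a(\rho(p)+t)^{-2}$. As $\beta<2$,
\[
\int_1^l\ell Z\,dt\le C\delta^2\int_{\rho(p)}^\infty\frac{\min\{F,1\}}{a^2}\,d\rho\le C\delta^\beta .
\]
By \eqref{start}, $Q(1)\le9(1+C\delta^\beta)\Theta^{2/3}$, and so the same bound holds for $Q(l)$. Since $J=a(T)^3\cos\theta/\mathcal A(l)$, we obtain $4H_0a(T)^2Z(l)\le6(1+C\delta^\beta)(\Theta J)^{2/3}$. This proves \eqref{contactineq}.

\textit{Step 4: the last assertion.} Let $V^\perp$ be the part of $V$ normal to $\dot c$. Then $|\frac{\nabla}{dt}(aV^\perp)|\le a|B|\le C\rho^{-2}$ on $\{\rho\ge\rho_0\}$. Integrate backward from $t=l$, taking $\rho_0$ large. We find $a|V^\perp|\le C$ and $e\le C\rho^{-2}\le\frac12$ until $c$ reaches $\{\rho=\rho_0\}$. On this part of $c$, the $\Omega$-coordinate moves a bounded distance and $\alpha\ge a^2/C$. The assertion follows from \eqref{lower} and \eqref{crude}.
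\end{proof}

We next construct test functions. Fix a $\Gamma$-orbit in $S_T$ and let $d$ be the distance to it. Let $\mu=\mu(d)\in[0,1]$ be a fixed smooth cutoff, equal to $1$ for $d\le\frac12$ and to $0$ for $d\ge1$.

\begin{lm}\label{test}
Assume one of the following.
\begin{enumerate}
\item $\tau=0$, $\e\in(0,\frac1{10})$, $\fint\Theta\le1-10\e$, and $\delta$ is small in terms of $\e$.
\item $\tau=\lambda^{-1/5}$, $\e=\lambda^{-4/3}$, $\delta\le C/\lambda$, and $\lambda$ is large.
\end{enumerate}
Then there is $\chi\in C^2(S_T)$ with $\inf\chi>0$ and
\begin{gather}
|\nabla\log\chi|\le C\big(\delta+\tau(1+d)^{-2}\big),\label{gradchi}\\
\frac{\LL\chi}\chi\ge\mathcal V+(1-\e)\Big(\frac{\tau^2}{(1+d)^4}-\tau\mu\Big)+6\e\big(\kappa+|\nabla\log\chi|^2\big).\label{super}
\end{gather}
\end{lm}

\begin{proof}[Proof of Lemma \ref{test}]
Any positive function $f$ with $|\Delta f|\le C(\delta^2+\tau(1+d)^{-4})f$ satisfies \eqref{gradchi}. Indeed, balls of radius $c/\delta$ are almost Euclidean, and on them the Newtonian potential of $\delta^2+\tau(1+d)^{-4}$ is uniformly small. So the Harnack inequality holds there. The estimate follows by differentiating Green's formula, since $\int_{\R^3}(1+|x'|)^{-4}|x-x'|^{-2}dx'\le C(1+|x|)^{-2}$.

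By \eqref{normV} and upper semicontinuity, there is a smooth $W>0$ with $\mathcal V/(1-\e)\le W\le C\delta^2$ such that $\|W\|_{L^{3/2}}\le(1-\e)Y$ in case (1), and $\|W\|_{L^{3/2}}\le(1+2\e)Y$ in case (2). Here we used $\beta>4/3$. The operator $\LL_\tau=\LL+\tau\mu-\tau^2(1+d)^{-4}$ is coercive on $S_T$ and on $S_T/\Gamma$, by Hardy's inequality.

We claim that $\LL_\tau-W$ is coercive on $S_T$. In case (1) this follows from \eqref{sobolev} and H\"older's inequality. Suppose it fails in case (2). As $W\in L^{3/2}$ is a compact perturbation, there is a positive $f\in H^1$ with $\LL_\tau f=\sigma Wf$ and $0<\sigma\le1$. By \eqref{gradchi}, $f$ is comparable to a constant on each ball of radius $C\lambda$. Summing over fundamental domains, we get
\[
\int(1+d)^{-4}f^2\le C\int\mu f^2,\qquad\int Wf^2\le C\lambda\int\mu f^2 .
\]
With \eqref{sobolev}, this yields
\[
\int f\LL f\le\Big(1-\frac{c\tau}\lambda\Big)\int Wf^2\le\Big(1-\frac{c\tau}\lambda\Big)(1+3\e)\int f\LL f .
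\]
This is impossible, because $\tau/\lambda=\lambda^{-6/5}$ is much larger than $\e$.

Let $\chi_0>0$ be the first eigenfunction of $\LL_\tau$ on $S_T/\Gamma$. Its eigenvalue $\nu_0$ lies in $(0,7\kappa]$. Solve $(\LL_\tau-W)v=W\chi_0$ in $H^1(S_T)$. Then $v\ge0$, and $\chi_1=\chi_0+v$ satisfies $\LL_\tau\chi_1=W\chi_1+\nu_0\chi_0$. So $\chi=\chi_1^{1-\e}$ satisfies \eqref{gradchi}. Finally, \eqref{super} follows from
\[
\frac{\LL\chi}\chi=(1-\e)\frac{\LL\chi_1}{\chi_1}+6\e\kappa+\frac{8\e}{1-\e}|\nabla\log\chi|^2.\qedhere
\]
\end{proof}

\begin{prop}[Volume ratio bound]\label{volume}
The expanders on $\M$ with links $\lambda^2\gamma_*$, $\lambda$ large, have uniformly bounded geometry. Their sectional curvatures at $p$ tend uniformly to $-\frac16$ as $a(p)\to0$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{volume}]
Given a small $\e>0$, fix $\rho_1$ so that $Ca(\rho_1)^\beta\le\e/100$ in \eqref{contactineq}. Proposition \ref{compact} provides $\Lambda$, and hence $\eta$. Suppose that $\delta$ is small and $\fint\Theta\le1-10\e$. Take $\chi$ from Lemma \ref{test}(1). Since $d_p$ is proper and $\inf\chi>0$, the minimum in Lemma \ref{contact} is attained, and $\xi\le C\delta\le\eta a(\rho_1)$. Now \eqref{super} and \eqref{contactineq} give $\e\xi^2/20\le C/T$, which is false for large $T$.

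Thus $\fint\Theta\to1$ uniformly as $\delta\to0$. By volume comparison, $\vol B(p,1)$ tends to the volume of a unit ball of curvature $-\frac16$. Lemma \ref{curv} and Proposition \ref{compact} now bound the geometry everywhere. A pointed limit with $a(p)\to0$ has $u=0$, so $\Ric=-\frac12g$. It attains equality in Bishop's inequality on the unit ball, which therefore has constant curvature.
\end{proof}

To use Lemma \ref{test}(2), we need to know that the lower bound in Proposition \ref{warp} is attained up to a constant. We use Gromov's fill-in inequality \cite{Gr,Ba}: if a compact spin $4$-manifold has $\scal\ge0$, and its boundary is connected and admits a $\Lambda$-Lipschitz map of nonzero degree to the unit $S^3$, then the mean curvature of the boundary is at most $3\Lambda$ somewhere.

\begin{lm}\label{deep}
For large $\lambda$ we have $\min_{\M}a\le C/\lambda$.
\end{lm}

\begin{proof}[Proof of Lemma \ref{deep}]
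Put $\e=c\min\{1,\min_\M a\}$, $I(\rho)=\int_0^\rho a^{-1}$ and $\psi=(1+\e I)/a$. For a small universal $c$, we have $1+\e I\ge\frac12$ and $aH\ge6\e$ on the range of $\rho$. So on this range $\psi'=-H\psi+\e a^{-2}\le0$ and $\psi''\ge H^2\psi-3\e Ha^{-2}\ge0$. On the cusp soliton, the metric $\psi^2g=(1+\e I)^2(dI^2+|dy|^2)$ is scalar flat. Therefore, on $\M$, \eqref{rho} gives
\[
\psi^3\scal(\psi^2g)=-6\Delta\psi+\scal(g)\psi=q\,(6\psi''-6k\psi'+F^2\psi)\ge0 .
\]
The group $\Gamma$ has a free subgroup of finite index. The corresponding cover of $\{\rho\le\lambda\}$ is an orientable manifold homotopy equivalent to a graph, so it is spin. Write $N=1+\e I(\lambda)\le1+C\e\log\lambda$. In the metric $\psi^2g$, the boundary has mean curvature $3\e N^{-2}+O(\lambda^{-2})$, and it admits a $C/(N\lambda)$-Lipschitz map of degree one to $S^3$. Hence $\e/N\le C/\lambda$, which gives $\e\le C/\lambda$.
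\end{proof}

\section{Perturbation of expanders}\label{s4}

For a metric and a vector field, put $E(g,X)=\Ric(g)+\frac12g-\frac12\mathscr L_Xg$. The DeTurck field of $g'$ relative to $g$ is $W^k=g'^{ij}(\Gamma'^k_{ij}-\Gamma^k_{ij})$. If $X=\nabla u$ and $g'=g+w$, then $E(g',X+W)=0$ reads
\begin{equation}\label{deturck}
Lw:=\Delta_uw+2\Rm(w)=2E(g,X)+E(g,X)*w+\mathcal Q(w).
\end{equation}
Here $\Rm(g)=\Ric$ fixes the sign of the action of curvature on $2$-tensors, and $\mathcal Q$ is the quadratic remainder of the Ricci--DeTurck operator, which does not involve $X$. We use unweighted Sobolev spaces, and put $\mathcal D^m=\{w\in H^m:\nabla_Xw\in H^{m-2}\}$ for $m\ge2$.

\begin{lm}\label{linear}
Let $(g,u)$ satisfy \eqref{AC}, but not necessarily \eqref{soliton}, and put $X=\nabla u$. Assume that $u\ge0$, that $\Delta u\ge1$ where $u\ge\Lambda_0$, and that on $\tM$
\[
\inj\ge\Lambda_0^{-1},\quad|X|^2\le\Lambda_0(1+u),\quad(1+u)|\nabla^j{\Rm}|+|\nabla^{j+1}X|\le\Lambda_j .
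\]
\begin{enumerate}
\item $L-\nu:\mathcal D^m\to H^{m-2}$ is Fredholm for $\nu\ge0$ and invertible for large $\nu$. If $\Delta u\ge0$, then $\Delta_u-\frac12$ is invertible on vector fields, between the same spaces.
\item There is a universal $\e_0>0$ such that, if $|E(g,X)|\le\e_0$ and \eqref{pinching} holds with $\e=\e_0$, then $L-\nu$ is invertible for all $\nu\ge0$, and $\|L^{-1}\|\le C(m,\Lambda)$.
\end{enumerate}
\end{lm}

\begin{proof}[Proof of Lemma \ref{linear}]
Let $P$ be $\Delta_u$ plus a term of order zero with bounded derivatives. Suppose that
\begin{equation}\label{coercive}
-\int\langle Pw,w\rangle e^\psi\ge c\int|w|^2e^\psi
\end{equation}
for all compactly supported $w$ and some bounded Lipschitz function $\psi$. Then $P$ is invertible. Indeed, Dirichlet problems on an exhaustion give an $L^2$ solution of $Pw=h$. The identity
\begin{equation}\label{energy}
-\int\langle\Delta_uw,w\rangle=\int\big(|\nabla w|^2+\tfrac12\Delta u\,|w|^2\big)
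\end{equation}
gives an $H^1$ bound. Applied to derivatives of $w$, it gives the $H^m$ bounds, since the commutators involve only $\Rm$, $\nabla X$, $\Rm*X$ and their derivatives, which are bounded. These steps, and uniqueness, are justified by cutoffs $\phi(u/R)$ with $R\to\infty$, whose derivatives along $X$ are bounded.

As $\Delta u\to2$ and $\Rm\to0$ at infinity, \eqref{energy} shows that $L-\nu$ satisfies \eqref{coercive} with $\psi=0$ after subtracting a compactly supported function. No subtraction is needed for large $\nu$, or for $\Delta_u-\frac12$. This proves (1).

For (2), put $I(h)=\int(|\nabla h|^2-2\langle\Rm(h),h\rangle)e^u$. We use the weighted form of Koiso's argument \cite{Ko}. Integration by parts gives
\[
\int|\nabla h|^2e^u\ge\int\nabla_ih_{jk}\nabla_jh_{ik}\,e^u\ge\int\big(\langle\Rm(h),h\rangle+(\tfrac12-\e_0)|h|^2\big)e^u .
\]
In an eigenbasis of $h$, the pinching implies
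\[
\langle\Rm(h),h\rangle=\sum_{i\ne j}\sec_{ij}h_ih_j\le\tfrac13\Big(\sum h_i^+\Big)\Big(\sum h_i^-\Big)+C\e_0|h|^2\le(\tfrac13+C\e_0)|h|^2 .
\]
So $I(h)\ge\frac17\int|h|^2e^u$. Expanding $\int|\nabla(e^{u/2}h)|^2\ge0$ also gives
\[
I(h)\ge\int\big(\tfrac14|X|^2+\tfrac12\Delta u-C|{\Rm}|\big)|h|^2e^u .
\]
Let $\psi=\min\{u,u_1\}$ and $h=e^{(\psi-u)/2}w$. Then
\[
-\int\langle Lw,w\rangle e^\psi=I(h)-\tfrac14\int_{\{u>u_1\}}|X|^2|h|^2e^u .
\]
Choose $\phi_1^2+\phi_2^2=1$ with $\phi_1=1$ on $\{u\le u_1/2\}$, $\phi_1=0$ on $\{u\ge u_1\}$ and $|\nabla\phi_i|^2\le C/u_1$. Apply the first lower bound for $I$ to $\phi_1h$ and the second to $\phi_2h$. For large $u_1=u_1(\Lambda)$, this proves \eqref{coercive} with $c=\frac18$.
\end{proof}

The DeTurck equation does not obviously produce gradient solitons. Bamler and Chen \cite{BC} showed that the gradient property persists along curves of solutions, and Kotschwar \cite{Kot} proved it for conical shrinkers. We give a direct argument.

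\begin{lm}\label{gradient}
Let $g-g_\gamma=O_\infty(r^{-2})$, $X=X_0$ for large $r$, and $E(g,X)=O_\infty(r^{-4})$. If $w\in\mathcal D^6$ is small and $E(g+w,X+W)=0$, then a diffeomorphism with displacement $O_\infty(r^{-3})$ pulls $(g+w,X+W)$ back to an expander with link $\gamma$.
\end{lm}

\begin{proof}[Proof of Lemma \ref{gradient}]
Elliptic regularity and the estimates above give $w\in H^m$ for all $m$. Let $V$ be a vector field on the end which commutes with $X_0$. Iterated Lie derivatives along such fields are bounded for $g$, and lie in every $H^m$ for $E(g,X)$. The difference quotients of $w$ along the flow of $V$ therefore solve linear equations whose right sides are bounded in $H^{m-2}$. Their operators differ from $\Delta+\nabla_X$ by terms whose coefficients tend to zero at infinity, so \eqref{energy} applies near infinity. Hence $\mathscr L_Vw\in H^m$, and by induction the same holds for iterated Lie derivatives. Sobolev embedding on dyadic annuli gives $w=O_\infty(r^{-2})$, and so $W=O_\infty(r^{-3})$.

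In the coordinates $(\log r,\theta)$, the field $X_0$ is constant and $W$ decays exponentially with all derivatives. So, near infinity, the compositions of flows $\phi^{X+W}_{-t}\circ\phi^{X_0}_t$ converge as $t\to\infty$ to a map with displacement $O_\infty(r^{-3})$ which sends $X_0$ to $X+W$. Extend it to a diffeomorphism by a cutoff, pull back, and call the resulting soliton $(g,X)$ again.

Put $u=\scal+2+|X|^2$, $\alpha=X^\flat-du$ and $\varpi=d\alpha=dX^\flat$. The soliton equation and the Bianchi identity give
\[
\nabla^i\varpi_{ij}=-\nabla_j\scal-2\Ric_{ij}X^i,\qquad X^i\varpi_{ij}=2\Ric_{ij}X^i+X_j-\nabla_j|X|^2 .
\]
Hence $\alpha_j=\nabla^i\varpi_{ij}+X^i\varpi_{ij}$. Since $\varpi(\alpha,\alpha)=0$, it follows that
\begin{equation}\label{divergence}
\nabla^i\big(e^u\varpi_{ij}\alpha^j\big)=e^u\big(|\alpha|^2+\tfrac12\varpi_{ij}\varpi^{ij}\big).
\end{equation}
Applying $d$ to the formula for $\alpha$, and using $\nabla X=\frac12g+O(r^{-2})$, we get $(\Delta+\nabla_X+Cr^{-2})|\varpi|\ge0$. For large $r$, both $e^{-3r^2/16}$ and $1+r^{-1}$ are supersolutions of this operator. As $\varpi\to0$, the maximum principle gives $|\varpi|\le Ce^{-3r^2/16}$. Interpolation with the bound for $\nabla^2\varpi$ gives $|\alpha|\le Ce^{-3r^2/32}$. Since $u=r^2/4+O(1)$, integrating \eqref{divergence} leaves no boundary term. So $\alpha=0$, that is, $X=\nabla u$.
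\end{proof}

\section{Proof of main results}\label{s5}

\begin{proof}[Proof of Theorem \ref{pinch}]
We begin with the pinching.

\begin{clm}\label{claim}
On every fixed bounded range of $\rho$, we have $s\to0$ as $\lambda\to\infty$, uniformly over all expanders on $\M$ with link $\lambda^2\gamma_*$.
\end{clm}

Suppose not. Then, along a sequence $\lambda\to\infty$, we have $s\ge c$ at a point where $\rho$ is bounded. This point is at bounded distance from $\{\rho=\rho_0\}$ by Proposition \ref{compact}, and $\nabla s$ is bounded. Apply the weak Harnack inequality for \eqref{s} along chains of balls. We find a point of $\Omega$ and a constant $s_0>0$ such that the additional hypothesis of Lemma \ref{contact} holds for every $x$ within distance $1$ of its $\Gamma$-orbit. Let $d$ be the distance to this orbit.

Choose $p$ with $\delta=a(p)\le C/\lambda$ by Lemma \ref{deep}, and take $\chi$ from Lemma \ref{test}(2). Let $x$ and $\xi$ be as in Lemma \ref{contact}. Then
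\[
\lambda^{-1}\le\xi\le C\big(\lambda^{-1}+\tau(1+d(x))^{-2}\big).
\]
By Proposition \ref{volume}, $\eta$ can be chosen independently of $\rho_1$. We may therefore take $a(\rho_1)=\xi/\eta$, and the error in \eqref{contactineq} becomes $C\xi^{2+\beta}+C/T$.

If $d(x)\le1$, the last assertion of Lemma \ref{contact} and \eqref{super} give $-\tau\le-s_0/C+o(1)$, which is false. If $d(x)>1$, then $\mu(x)=0$, and we obtain
\[
\frac{\tau^2}{2(1+d)^4}+6\lambda^{-2-4/3}\le\frac{C\tau^3}{(1+d)^6}+C\lambda^{-2-\beta}+\frac CT .
\]
This is false as well, since $\tau\to0$ and $\beta>4/3$. The claim is proved.

By Claim \ref{claim} and \eqref{harnack}, a pointed limit with $\lambda\to\infty$ and bounded $\rho$ has $q=0$ and $B=0$. Locally it is a warped product $d\rho^2+a^2h$, and \eqref{soliton} forces $\Ric(h)=0$. As $h$ is three-dimensional, it is flat. So the limit has the curvature of the cusp soliton. Points with $\rho\to-\infty$ are covered by Proposition \ref{volume}, and points with $\rho\to+\infty$ by Lemma \ref{asym}. This proves \eqref{pinching}.
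\medskip

We turn to existence. Near infinity, the hyperbolic metric of curvature $-\frac16$ on $\M$ has the normal form $dx^2+e^{2H_0x}\gamma_x$, where $\gamma_x=\gamma_*+O(e^{-2H_0x})$ with all derivatives. Put $\rho=x-x_\lambda$, with $x_\lambda$ chosen so that $\lambda a(\rho)\to e^{H_0x}$ as $\lambda\to\infty$. Let $\phi(\rho)$ be a cutoff equal to $0$ for $\rho\le1$ and to $1$ for $\rho\ge2$. Fix a large $x_0$. On $\{x\ge x_0+1\}$ define
\[
g=dx^2+\lambda^2a(\rho)^2\gamma_*-2\phi(\rho)\Ric(\gamma_*),\qquad u=U(\rho).
\]
Interpolate over $[x_0,x_0+1]$ with the hyperbolic metric and $u=0$. Take as radial coordinate the function $r\sim\rho$ with $\frac r2\partial_r=F\partial_\rho$. By Lemma \ref{cusp}, for $\lambda$ large in terms of $x_0$, this pair satisfies the hypotheses of Lemma \ref{linear} with constants independent of $x_0$ and $\lambda$. It also satisfies \eqref{pinching} with $\e=\e_0$.

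The error $E=E(g,\nabla u)$ vanishes in the hyperbolic part. Together with its derivatives, it is $O(e^{-2H_0x})$ where $x\ge x_0$ and $\rho\le2$; beyond the interpolation and for $\rho\le1$, it equals $\Ric(\gamma_*)$. For $\rho\ge2$ the correction in $g$ cancels this term, and $E=O_\infty(\lambda^{-2}\rho^{-4})$, with uniform bounds for all derivatives at this rate. Thus
\[
\|E\|_{H^4}^2\le C\big(e^{-H_0x_0}+\lambda^{-1}\big).
\]
The space $H^4$ is an algebra with uniform constants. For large $x_0$ and $\lambda$, Lemma \ref{linear}(2) and the contraction principle give a small solution $w\in\mathcal D^6$ of \eqref{deturck}. Lemma \ref{gradient} turns it into an expander with link $\lambda^2\gamma_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\lambda$ so that Theorem \ref{pinch} holds with $\e=\e_0$. By Marques \cite{Ma}, the space of metrics of positive scalar curvature on $\Sigma$ is path connected modulo diffeomorphisms. After changing the identification of $\partial\mathcal N$ with $\Sigma$, there is thus a smooth path $\gamma_\sigma$, $\sigma\in[0,1]$, of such metrics from $\lambda^2\gamma_*$ to $\gamma$. We count expanders along it, with the signs used in \cite{Wh,BC}. The degree in \cite{BC} is stated for cones of nonnegative scalar curvature, so we include the argument.

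Let $\bar g_\sigma$ be a smooth family of metrics on $\M$ equal to $g_{\gamma_\sigma}-2\Ric(g_{\gamma_\sigma})$ near infinity, and extend $X_0$ to $\M$. Then $E(\bar g_\sigma,X_0)=O_\infty(r^{-4})$. Consider triples $(\sigma,g,X)$ with $g-\bar g_\sigma$ and $X-X_0$ in $H^\infty=\bigcap H^m$, modulo diffeomorphisms with displacement in $H^\infty$. Let $\mathcal Z$ be the set of classes of expanders with links $\gamma_\sigma$. It is compact, by Proposition \ref{compact} and Lemma \ref{asym}.

\textit{Step 1: slices.} Let $z_i=(\sigma_i,g_i,X_i)$ be an expander, and put $g_{i,\sigma}=g_i+\bar g_\sigma-\bar g_{\sigma_i}$. A diffeomorphism $\Phi$ brings a nearby triple to the form $(\sigma,g_{i,\sigma}+w,X_i+W)$ exactly when
\[
\Delta_{g,g_{i,\sigma}}\Phi+d\Phi(X)=X_i\circ\Phi .
\]
Write $\Phi=\exp V$ and apply the inverse of the fiber derivative of $\exp$. Since the products $|X_i||\nabla^j{\Rm}|$ are bounded, the only term with an unbounded coefficient is $\nabla_{X_i}V$. The linearization at $z_i$ is $\Delta_u-\frac12$. By Lemma \ref{linear}(1), there is a solution $V\in\mathcal D^{m+1}$ depending smoothly on $\sigma$ and on the perturbation of $(g,X)$ in $H^m\times H^{m-1}$, for $m\ge6$. By \eqref{energy}, it is the only solution in $H^\infty$ that is small in $C^2$.

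Suppose that diffeomorphisms $\Phi_j$ carry triples converging to an expander $z$ to triples converging to an expander $z'$. Near infinity they conjugate vector fields close to the expanding field $X_0$, and their displacements tend to zero at infinity. So the displacements are uniformly small there. Hence the $\Phi_j$ subconverge to an isometry which is the identity near infinity, and which is therefore the identity if $z=z'$. It follows that $\mathcal Z$ is Hausdorff, and that every class near $z_i$ has a unique small representative in the slice.

\textit{Step 2: reduction to finite dimensions.} At each $z_i$, choose finitely many compactly supported smooth tensors spanning the cokernel of $L$. Transport them to nearby triples by the map $\Phi$ of Step 1, and multiply by a cutoff function of $|\sigma-\sigma_i|^2+\|g-\Phi^*g_{i,\sigma}\|_{L^2}^2$ with small support. Finitely many $z_i$ suffice, by compactness. We obtain equivariant tensors $e_1,\dots,e_n$, defined near $\mathcal Z$, which span the cokernel of $L$ at every point of $\mathcal Z$.

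Let $\mathcal Y$ be a small neighborhood of $\mathcal Z\times\{0\}$ in the set of classes $(\sigma,g,X,t)$, $t\in\R^n$, with
\[
E(g,X)=\sum t_je_j .
\]
By the implicit function theorem in the slices and elliptic regularity, $\mathcal Y$ is a smooth $(n+1)$-manifold and $\sigma:\mathcal Y\to[0,1]$ is a submersion. By Lemma \ref{gradient}, the zero set of $t:\mathcal Y\to\R^n$ is exactly the compact set $\mathcal Z$.

\textit{Step 3: orientation.} Let $z\in\mathcal Z$. Using the slice centered at $z$, the tangent space of the fiber $\mathcal Y_\sigma$ is the kernel of the surjection $(w,t)\mapsto\frac12L_zw+\sum t_je_j$. Its determinant line is therefore that of the Fredholm operator $L_z$. By Lemma \ref{linear}(1), the homotopy $L_z-\nu$, $\nu\ge0$, ends in invertible operators. It orients this line, continuously in $z$. After shrinking $\mathcal Y$, we obtain an orientation of its fibers. If $L_z-\nu$ is invertible for all $\nu\ge0$, then $dt:T_z\mathcal Y_\sigma\to\R^n$ is an orientation preserving isomorphism.

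Since $t^{-1}(0)$ is compact, the Brouwer degrees of $t|_{\mathcal Y_0}$ and $t|_{\mathcal Y_1}$ at $0$ agree. By Theorem \ref{pinch} and Lemma \ref{linear}(2), the map $t|_{\mathcal Y_0}$ has at least one zero, and each zero contributes $+1$. So the degree is positive, and $t|_{\mathcal Y_1}$ has a zero. This is an expander on $\M$ with link $\gamma$.
\end{proof}

\section{Proof of Corollary \ref{conj}}\label{s6}

\begin{proof}[Proof of Corollary \ref{conj}]
Assume first that $\scal(\gamma)>6$, and let $(g,u)$ be the expander given by Theorem \ref{main}. Its scalar curvature is positive near infinity, so $v=\max\{-\scal,0\}$ has compact support. By \eqref{ids} and $|{\Ric}|^2\ge\frac14\scal^2$, we have $\Delta_uv\ge-v+\frac12v^2$ in the sense of distributions. Also
\[
\int_\M\Delta_uv=-\int_\M v\,\Delta u=-\int_\M v(2-v).
\]
Together these give $\int_\M v(2-v)\le0$. As $0\le v\le2$, the continuous function $v$ takes only the values $0$ and $2$. It vanishes near infinity, so $v\equiv0$.

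If only $\scal(\gamma)\ge6$, apply this to the links $(1-1/j)\gamma$. By Proposition \ref{compact}, the resulting expanders subconverge to an expander on $\M$ with link $\gamma$ and nonnegative scalar curvature.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BC} R. H. Bamler and E. Chen, \textit{Degree theory for 4-dimensional asymptotically conical gradient expanding solitons}, arXiv:2305.03154.
\bibitem{BCC} R. H. Bamler, E. Chen and R. J. Conlon, \textit{A non-K\"ahler expanding Ricci soliton with a K\"ahler tangent cone at infinity}, arXiv:2603.25082.
\bibitem{Ba} C. B\"ar, \textit{Dirac eigenvalues and the hyperspherical radius}, arXiv preprint, 2024.
\bibitem{CG} S.-Y. A. Chang and Y. Ge, \textit{Compactness of conformally compact Einstein manifolds in dimension 4}, Adv. Math. 340 (2018).
\bibitem{CN} J. Cheeger and A. Naber, \textit{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
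\bibitem{CD} R. J. Conlon and A. Deruelle, \textit{Expanding K\"ahler--Ricci solitons coming out of K\"ahler cones}, J. Differential Geom. 115 (2020).
\bibitem{CH} J. S. Crisp and J. A. Hillman, \textit{Embedding Seifert fibred 3-manifolds and $\mathrm{Sol}^3$-manifolds in 4-space}, Proc. London Math. Soc. 76 (1998).
\bibitem{De} A. Deruelle, \textit{Smoothing out positively curved metric cones by Ricci expanders}, Geom. Funct. Anal. 26 (2016).
\bibitem{GS} P. Gianniotis and F. Schulze, \textit{Ricci flow from spaces with isolated conical singularities}, Geom. Topol. 22 (2018).
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \textit{Elliptic partial differential equations of second order}, Springer, 2001.
\bibitem{Gr} M. Gromov, \textit{Four lectures on scalar curvature}, arXiv:1908.10612.
\bibitem{Hs} M. Hsiao, \textit{Rotationally symmetric Ricci flow on $\R^{n+1}$}, arXiv preprint, May 2025.
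\bibitem{Ko} N. Koiso, \textit{Non-deformability of Einstein metrics}, Osaka J. Math. 15 (1978).
\bibitem{Kot} B. Kotschwar, \textit{Ricci flows which terminate in cones}, arXiv:2401.00607.
\bibitem{Lee} J. M. Lee, \textit{The spectrum of an asymptotically hyperbolic Einstein manifold}, Comm. Anal. Geom. 3 (1995).
\bibitem{LQS} G. Li, J. Qing and Y. Shi, \textit{Gap phenomena and curvature estimates for conformally compact Einstein manifolds}, Trans. Amer. Math. Soc. 369 (2017).
\bibitem{LW} J. Lott and P. Wilson, \textit{Note on asymptotically conical expanding Ricci solitons}, arXiv:1605.02128.
\bibitem{Lu} P. Lu, \textit{A local curvature bound in Ricci flow}, Geom. Topol. 14 (2010).
\bibitem{Ma} F. C. Marques, \textit{Deforming three-manifolds with positive scalar curvature}, Ann. of Math. 176 (2012).
\bibitem{Na} H. Nakajima, \textit{Self-duality of ALE Ricci-flat 4-manifolds and positive mass theorem}, Adv. Stud. Pure Math. 18-I (1990).
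\bibitem{NW} J. Nienhaus and M. Wink, \textit{New expanding Ricci solitons starting in dimension four}, arXiv:2307.16683.
\bibitem{Pe} G. Perelman, \textit{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem{Ra} D. Ramos, \textit{An asymptotically cusped three dimensional expanding gradient Ricci soliton}, arXiv:1211.4513.
\bibitem{SY} R. Schoen and S.-T. Yau, \textit{Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. 92 (1988).
\bibitem{SS} F. Schulze and M. Simon, \textit{Expanding solitons with non-negative curvature operator coming out of cones}, Math. Z. 275 (2013).
\bibitem{WW} G. Wei and W. Wylie, \textit{Comparison geometry for the Bakry--Emery Ricci tensor}, J. Differential Geom. 83 (2009).
\bibitem{Wh} B. White, \textit{The space of $m$-dimensional surfaces that are stationary for a parametric elliptic functional}, Indiana Univ. Math. J. 36 (1987).
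\end{thebibliography}

\end{document}
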